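# One-sided pressure bounds and the endpoint $L^\infty_tL^{3/2}_x$ regularity criterion for the Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a suitable weak solution of the three-dimensional Navier–Stokes equations is regular wherever the negative part of its pressure is bounded in $L^\infty_tL^{3/2}_x$. We assume no smallness and impose no extra condition on the velocity. This settles the pressure analogue of the Escauriaza–Seregin–Šverák theorem, in a local and one-sided form. For the positive part of the Bernoulli pressure we prove the local Serrin criterion on the whole critical line, including both endpoints. The main step shows that a one-sided critical bound on the pressure, of any size, forces a scale-invariant bound on the kinetic energy.

## 1. Introduction

We consider
$$\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=0,\qquad \operatorname{div}u=0 \tag{1.1}$$
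in three dimensions. For $z=(x,t)$ let $Q_r(z)=B_r(x)\times(t-r^2,t)$. A *suitable weak solution* is a distributional solution with $u\in L^\infty_tL^2_x\cap L^2_tH^1_x$ and $p\in L^{3/2}_{t,x}$ that satisfies the local energy inequality. A point $z$ is *regular* if $u$ is bounded in some $Q_r(z)$, and *singular* otherwise. We write $b_\pm=\max(\pm b,0)$. The norm of $p$ in $L^q_tL^s_x$ is scale invariant when
$$\frac2q+\frac3s=2,\qquad \frac32\le s\le\infty. \tag{1.2}$$

### Known results

*Two-sided conditions.* For the Cauchy problem, Berselli and Galdi [BG] proved regularity if $p\in L^q_tL^s_x$ with (1.2) and $s>3/2$, or if the $L^\infty_tL^{3/2}_x$ norm of $p$ is small. Constantin [Co] needs this smallness only on sets of small measure. Escauriaza, Seregin and Šverák [ESS] proved regularity if $u\in L^\infty_tL^3_x$. Whether the weaker condition $p\in L^\infty_tL^{3/2}_x$ suffices is the case $s=3/2$ of the Open Problem stated by Barker and Wang [BW]. Under the bound $p\in L^\infty_tL^{3/2,\infty}_x$, the singular set at the first blow-up time is known to have dimension less than one [BW, §1.4].

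*One-sided conditions.* Let $G$ be $p_-$ or $(p+\frac12|u|^2)_+$. Seregin and Šverák [SS] proved regularity if $G$ has a majorant whose local Newtonian potential is uniformly bounded and left continuous in time. Neustupa and Yang [NY] proved regularity if $G\log^{1+\gamma}(1+G)\in L^\infty_tL^{3/2}_x$ for some $\gamma>0$. Both results concern the whole space.

*Local conditions with a paraboloid.* Nečas and Neustupa [NN] combined a critical condition on $p_-$ inside a space-time paraboloid with a Serrin condition on $u$ outside it; see also [N2]. Neustupa [N1] showed that the velocity condition alone suffices if the paraboloid is narrow enough. The endpoint case of that result is treated in [BFP].

Here we keep the pressure condition and remove the velocity condition.

### Results

**Theorem 1.** Let $(u,p)$ be a suitable weak solution in $Q_R(z_0)$, and let $q,s$ satisfy (1.2). Then $z_0$ is regular if one of the following holds in $Q_R(z_0)$.

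1. $p_-\in L^q_tL^s_x$ and $\frac32\le s\le2$. In particular, $p_-\in L^\infty_tL^{3/2}_x$ suffices.
2. $(p+\frac12|u|^2)_+\in L^q_tL^s_x$ and $\frac32\le s\le\infty$.
3. $2<s\le\infty$, and $a(t)=\|p_-(t)\|_{L^s}$ satisfies $a\log^{1+\eta}(e+a)\in L^q$ for some $\eta>0$.

Parts 1 and 3 cover every subcritical Lebesgue condition on $p_-$. I do not know whether the logarithm in part 3 can be removed.

**Theorem 2.** Let $T<\infty$ and let $u\in C([0,T);H^2(\mathbb R^3))$ solve (1.1) with $p=R_iR_j(u_iu_j)$, where $R_i$ are the Riesz transforms. Let $G$ be $p_-$ or $(p+\frac12|u|^2)_+$, and suppose that $\sup_{t<T}\|G(t)\|_{L^{3/2,\infty}}<\infty$. Then:

(a) Any singularity is of Type I, in the sense that
$$\sup_{t<T}\ \sup_{y\in\mathbb R^3,\,r>0}\ \frac1r\int_{B_r(y)}|u(x,t)|^2dx<\infty .$$

(b) There are at most finitely many singular points at time $T$.

(c) If $(x_*,T)$ is singular and $0<\beta<\beta'<\frac12$, then
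$$\liminf_{t\uparrow T}\frac1{|\log(T-t)|}\int_{(T-t)^{\beta'}<|x-x_*|<(T-t)^{\beta}}G(x,t)^{3/2}dx>0 .$$

(d) The criterion of [N1] holds for every aperture $\alpha>0$. That is, $(x_*,T)$ is regular if, near that point, the restriction of $u$ to $\{|x-x_*|>\alpha\sqrt{T-t}\}$ lies in $L^{q_1}_tL^{s_1}_x$ with $2/q_1+3/s_1=1$ and $q_1<\infty$.

The rate in (c) is the one a singularity with $|u|\le C(|x-x_*|+\sqrt{T-t})^{-1}$ would have, since then $\int G^{3/2}\le C\int|u|^3\le C|\log(T-t)|$ near $T$.

**Corollary 3.** A Leray–Hopf solution on $\mathbb R^3$ with $H^1$ initial data and $p_-\in L^\infty(0,T;L^{3/2})$, where $p=R_iR_j(u_iu_j)$, is smooth on $\mathbb R^3\times(0,T]$.

This contains the $L^\infty_tL^3_x$ criterion of [ESS], whose backward uniqueness theorem we use. For the Navier–Stokes equations it also removes the logarithm from [NY].

### The method

As in [SS], a one-sided pressure bound makes the scaled kinetic energy almost monotone in the radius. Under a critical hypothesis the errors are not summable over scales, so monotonicity alone gives no bound. We pay for these errors with dissipation.

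Suppose the scaled energy reaches a large value $M^2$. We follow it backward in time along a paraboloid, as in [NN, N1], but with an aperture that grows with $M$. The energy stays comparable to $M^2$ over many scales. The momentum equation then forces an average dissipation of at least $cM^{1/2}$ per scale, which exceeds the error when $M$ is large.

### Quoted facts

**(F1)** [CKN, LS]. There are absolute constants $\varepsilon_0,C$ such that a suitable weak solution with $r^{-2}\int_{Q_r}(|u|^3+|p|^{3/2})\le\varepsilon_0$ satisfies $|u|\le C/r$ in $Q_{r/2}$. The velocity is bounded in a relative neighbourhood of each regular point. The singular set, including points at the final time, has zero one-dimensional parabolic Hausdorff measure.

**(F2)** [Se]. If $u$ is bounded in $Q_r$, then each spatial derivative of $u$ is bounded in $Q_{r/2}$, in terms of $r$, $\|u\|_{L^\infty(Q_r)}$ and $\|\nabla u\|_{L^2(Q_r)}$.

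**(F3)** [ESS, §§4–5]. Suppose that $\omega,\nabla\omega,\nabla^2\omega,\partial_t\omega$ are bounded and $|\partial_t\omega-\Delta\omega|\le C(|\omega|+|\nabla\omega|)$.

- If this holds on a half-space times $(-1,0)$ and $\omega(\cdot,0)=0$, then $\omega\equiv0$ there.
- If this holds on $\mathbb R^3\times I$, with $I$ an open interval, and $\omega$ vanishes on a ball times $I$, then $\omega\equiv0$.

## 2. A weighted energy

To allow for localization, in Sections 2–5 we work with a divergence-free field
$$v\in C([0,T);H^2(\mathbb R^3))\cap L^\infty(0,T;L^2),\qquad T<\infty,$$
that solves
$$\partial_tv-\Delta v+v\cdot\nabla v+\nabla\pi=f,\qquad \pi=R_iR_j(v_iv_j),\qquad f\in L^1(0,T;L^2\cap L^3). \tag{2.1}$$
Then $\partial_tv\in L^1_{\rm loc}([0,T);L^2)$, which justifies the differentiations below. Put $\|f\|_*=\|f\|_{L^1_tL^3_x}$, a scale-invariant norm, and $H=\pi+\frac12|v|^2$.

We treat two cases together: **case P**, where $G=\pi_-$, and **case H**, where $G=H_+$.

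Define the weights
$$w_r(x)=\frac{r^2}{(r^2+|x|^2)^{3/2}},\qquad k_r(x)=\frac{r^2}{(r^2+|x|^2)^{5/2}}.$$
Fix a centre, translated to the origin, and define the following scale-invariant functions of $(r,t)$:
$$\Theta=\int|v|^2w_r,\qquad D=r^2\int|\nabla v|^2w_r,\qquad Y=\int(x\cdot v)^2k_r,\qquad K=r^2\int Gk_r,$$
$$N=\int\big(|x\times v|^2+r^2\pi_+\big)k_r\ \ \text{in case P},\qquad N=\int\big((x\cdot v)^2+r^2H_-\big)k_r\ \ \text{in case H}.$$
Note that $Y\le\Theta$, and that $Y\le N$ in case H.

Let $m(t)$ be the supremum of $\Theta^{1/2}$ over all centres and radii. It is a norm of $v(t)$, bounded by $C\|v(t)\|_3$, so it is continuous on $[0,T)$. Since $w_r\ge2^{-3/2}/r$ on $B_r$,
$$\int_{B_r(y)}|v|^2\le Cm(t)^2r\qquad\text{for all }y,r. \tag{2.2}$$

The first lemma is a smoothed form of the identities used in [SS].

**Lemma 4.** In both cases, $r\partial_r\Theta\ge3N-6K$.

*Proof.* Direct differentiation gives
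$$r\partial_r\Theta=\int(2|x|^2-r^2)|v|^2k_r .$$
Test $\partial_i\partial_j(v_iv_j)+\Delta\pi=0$ with $-r^2(r^2+|x|^2)^{-1/2}$. The cutoff errors at infinity vanish because $v\otimes v$ and $\pi$ lie in $L^2$. We obtain
$$0=\int\big[(r^2+|x|^2)|v|^2-3(x\cdot v)^2+3r^2\pi\big]k_r .$$
Adding this identity once, or subtracting it twice, gives
$$r\partial_r\Theta=3\int\big(|x\times v|^2+r^2\pi\big)k_r=6\int\big((x\cdot v)^2-r^2H\big)k_r .$$
This equals $3(N-K)$ in case P and $6(N-K)$ in case H. ∎

**Lemma 5.** At almost every time at which $m(t)\le M$,
$$\int_{B_r(y)}(|v|^4+\pi^2)\le CM^2\int_{B_{3r}(y)}|\nabla v|^2+\frac{CM^4}r, \tag{2.3}$$
$$r^2\partial_t\Theta+2D\le CM^2+CM(D^{1/2}+M)Y^{1/2}+CMr^2\|f\|_3, \tag{2.4}$$
$$r^2\partial_t\Theta+D\le C_0M^2(1+Y)+C_0Mr^2\|f\|_3 . \tag{2.5}$$
The constants $C$ and $C_0\ge1$ are absolute.

*Proof.* By scaling, take $r=1$. Let $b=\phi v$, where $\phi$ is a cutoff equal to $1$ on $B_2(y)$ and supported in $B_3(y)$. We use Hedberg's argument [He]. Comparing $b(x)$ with its average on $B_\rho(x)$ and using (2.2), we get
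$$|b(x)|\le C\rho\,|\nabla b|^*(x)+CM/\rho\qquad\text{for all }\rho>0,$$
where $*$ denotes the maximal function. Optimizing in $\rho$ gives $|b|^2\le CM|\nabla b|^*$. Hence
$$\int_{B_2(y)}|v|^4\le CM^2\int|\nabla b|^2\le CM^2\int_{B_3(y)}|\nabla v|^2+CM^4 .$$
The part of $\pi$ generated by $v\otimes v\,1_{B_2(y)}$ is controlled by this quantity, by the $L^2$ boundedness of $R_iR_j$. On $B_1(y)$ the remaining part is at most $C\int_{|x-y|>2}|v|^2|x-y|^{-3}dx\le CM^2$. This proves (2.3).

Integrating (2.3) against $k_1(y)\,dy$ gives $\int(|v|^4+\pi^2)k_1\le CM^2(D+M^2)$. Since $\nabla w_1=-3xk_1$, the energy identity reads
$$\partial_t\Theta+2D=\int|v|^2\Delta w_1-3\int(|v|^2+2\pi)(x\cdot v)k_1+2\int f\cdot v\,w_1 .$$
We have $|\Delta w_1|\le Cw_1$ and $\int|f|^2w_1\le C\|f\|_3^2$. So Cauchy–Schwarz gives (2.4), and Young's inequality gives (2.5). ∎

Let $t(r)$, $r_1\le r\le r_2$, be a decreasing $C^1$ path along which $m\le M$, and put $\Phi(r)=\Theta(r,t(r))$. Lemma 4 and (2.5) give
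$$\Phi(r_2)-\Phi(r_1)\ge\int_{r_1}^{r_2}(3N-6K)\frac{dr}r+\int_{r_1}^{r_2}\big[D-C_0M^2(1+Y)\big]\frac{|t'(r)|}{r^2}\,dr-C_0M\|f\|_* , \tag{2.6}$$
where the integrands are evaluated at $(r,t(r))$.

The next lemma says that a concentration of energy must be preceded by dissipation. In case P, the closer the field is to being radial, the shorter the time in which this dissipation occurs.

**Lemma 6.** There are absolute constants $\ell_0,C_1\ge1$ and $\gamma\in(0,1)$ with the following property. Let $M\ge C_1(1+\|f\|_*)$ and $\Theta(r,t_1)\ge M^2/4$. Let $\ell>0$ satisfy
$$\ell=\ell_0\ \ \text{in case H},\qquad C_1N(r,t_1)^{1/2}/M\le\ell\le1\ \ \text{in case P}.$$
Put $\tau=\gamma\ell^2r^2/M$. If $m\le M$ on $[t_1-\tau,t_1]\subset[0,T)$, then
$$\int_{t_1-\tau}^{t_1}\!\int|\nabla v|^2w_r\,dx\,dt\ge\gamma^2M .$$

*Proof.* Take $r=1$. By (2.2) there is an absolute $A\ge1$ such that
$$\int_{|x|>A}|v|^2w_1\le(M/16)^2\qquad\text{whenever }m(t)\le M. \tag{2.7}$$
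Write $\|\cdot\|$ for the norm of $L^2(B_A)$. Write $v_\ell$ for the mollification of $v$ with a standard kernel supported in $B_\ell$.

*Step 1: $\|v_\ell(t_1)\|\le M/16$.* By (2.2), $|v_\ell|\le CM/\ell$. This settles case H if $\ell_0$ is large.

In case P, put $Z=x\times v$ and $v^\sigma(x)=\sigma^2v(\sigma x)$ for $0<\sigma\le1$. Since $\operatorname{div}v=0$, we have $\operatorname{curl}Z=-2v-x\cdot\nabla v$, and therefore
$$\partial_\sigma v^\sigma=-\operatorname{curl}\,[Z(\sigma\,\cdot)]. \tag{2.8}$$
Consequently
$$\|\partial_\sigma(v^\sigma)_\ell\|\le C\ell^{-1}\sigma^{-3/2}\|Z\|_{L^2(B_{A+1})}\le C\ell^{-1}\sigma^{-3/2}N^{1/2}.$$
Also $\|(v^\sigma)_\ell\|\le C\sigma M$ by (2.2). Integrating from $\sigma$ to $1$ gives
$$\|v_\ell\|\le C\sigma M+C\sigma^{-1/2}\ell^{-1}N^{1/2}\le C\big(\sigma+\sigma^{-1/2}C_1^{-1}\big)M .$$
Choose $\sigma$ small and then $C_1$ large.

*Step 2.* Suppose that $\int_{t_1-\tau}^{t_1}D\,dt<\gamma^2M$. Then $D(t_2)\le\gamma M^2/\ell^2$ at some time $t_2$ in this interval, so
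$$\|v(t_2)-v_\ell(t_2)\|\le C\ell D(t_2)^{1/2}\le C\gamma^{1/2}M .$$
Moreover, since $\ell\le\ell_0$,
$$\int_{t_1-\tau}^{t_1}(D^{1/2}+M)\,dt\le(\tau\gamma^2M)^{1/2}+M\tau\le C\gamma\ell . \tag{2.9}$$
By (2.1) and (2.3),
$$\|\partial_tv_\ell\|\le C\ell^{-1}M(D^{1/2}+M)+C\|f\|_3 .$$
Hence $\|v_\ell(t_2)-v_\ell(t_1)\|\le C\gamma M+C\|f\|_*$. With Step 1 and (2.7), this gives
$$\Theta(t_2)^{1/2}\le M/8+C\gamma^{1/2}M+C\|f\|_*\le M/4$$
if $\gamma$ is small and $C_1$ is large. Now (2.4), (2.9) and $Y\le M^2$ give
$$\Theta(t_1)\le M^2/16+C\gamma M^2+CM\|f\|_*<M^2/4,$$
after decreasing $\gamma$ and increasing $C_1$ if necessary. This is a contradiction. ∎

## 3. The scale-invariant energy bound

From now on we assume that, for almost every $t$,
$$G(x,t)\le g(x,t)+h(t),\qquad g,h\ge0,\qquad h\in L^{3/2}(0,T). \tag{3.1}$$
Let $q,s$ satisfy (1.2) and put $a(t)=\|g(t)\|_{L^{s,\infty}}$, with $L^{\infty,\infty}=L^\infty$. We assume one of the following.

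- **(A)** $a\in L^q(0,T)$, and in case P also $q\ge4$.
- **(B)** $q<\infty$ and $\tilde a:=a\log^{1+\eta}(e+a)\in L^q(0,T)$ for some $\eta>0$.

Hölder's inequality gives, for every centre,
$$K(r,t)\le Ca(t)r^{2/q}+Ch(t)r^2. \tag{3.2}$$

**Proposition 7.** $\sup_{t<T}m(t)<\infty$.

*Proof.* Let $C_\sharp\ge1$ be an absolute constant, to be fixed at the end. If $q<\infty$, we move the initial time towards $T$ so that $\|a\|_{L^q}$ is as small as we wish in terms of $C_\sharp$ and $s$. Suppose that $m$ is unbounded. Below, $M$ is large and $o(\cdot)$ refers to $M\to\infty$.

*Step 1: the path.* Let $t_0$ be the first time at which $m(t_0)=M$. Then $t_0\to T$. Choose a centre and a radius $r_0$ with $\Theta(r_0,t_0)\ge\frac34M^2$.

Let $E=\sup_t\|v(t)\|_2^2$. Since $\Theta(r,t)\le E/r$, we have $r_0<r_*:=8E/M^2$. Set
$$n=C_\sharp M^{3/2},\qquad r_1=\min(e^nr_0,r_*),\qquad \delta=\frac1{20C_0},\qquad \mu(r)=|\log r|^{-1-\eta/2},$$
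with $\eta=1$ under (A). Note that $\int_0^{r_*}\mu\,dr/r=o(1)$. Put
$$\kappa_0=\delta/n\ \ \text{in case P},\qquad\kappa_0=\delta\ \ \text{in case H},\qquad\kappa(r)=\kappa_0+\mu(r).$$
Define the path by
$$t(r_0)=t_0,\qquad t'(r)=-\kappa(r)\,r/M^2,\qquad r_0\le r\le r_1 .$$
For large $M$ it stays in $(0,t_0]$, where $m\le M$. For any $b\ge0$, a change of variables gives
$$\int_{r_0}^{r_1}b(t(r))\,\kappa(r)r^2\,\frac{dr}r\le M^2\int_0^Tb\,dt. \tag{3.3}$$

*Step 2: the pressure error.* We claim that
$$6\int_{r_0}^{r_1}K\,\frac{dr}r\le\frac{M^2}4 . \tag{3.4}$$
Under (A), Hölder's inequality and (3.3) give
$$\int_{r_0}^{r_1}a\,r^{2/q}\frac{dr}r\le n^{1-1/q}\Big(\frac{M^2}{\kappa_0}\Big)^{1/q}\|a\|_{L^q}\le CC_\sharp\|a\|_{L^q}\cdot\begin{cases}M^{3/2+2/q}&\text{in case P},\\ M^{3/2+1/(2q)}&\text{in case H}.\end{cases}$$
If $q=\infty$, this is $o(M^2)$. If $q<\infty$, the exponent of $M$ is at most $2$ and $\|a\|_{L^q}$ is small.

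Under (B), distinguish whether or not $a\le r^{-1/q}$. This gives $a\le r^{-1/q}+o(1)\mu(r)\tilde a$ for $r\le r_*$. Since $\mu\le\kappa$, (3.3) yields
$$\int_{r_0}^{r_1}a\,r^{2/q}\frac{dr}r\le o(1)+o(1)\Big(\int_{r_0}^{r_1}\tilde a^q\mu r^2\frac{dr}r\Big)^{1/q}\Big(\int_{r_0}^{r_1}\mu\frac{dr}r\Big)^{1-1/q}=o(M^{2}).$$
Finally, $h\log^{1+\eta}(e+h)\in L^1$. So the last computation with $q=1$ shows that $\int hr^2\,dr/r=o(M^2)$ under either assumption. By (3.2), the claim follows.

*Step 3: the energy persists over $n$ scales.* In (2.6), the term containing $1+Y$ equals $C_0\int\kappa(1+Y)\,dr/r$.

- In case P we have $1+Y\le2M^2$, so this term is at most $2C_0M^2(\delta+o(1))=M^2/10+o(M^2)$.
- In case H we have $Y\le N$ and $C_0\kappa\le1$, so it is at most $n+\int N\,dr/r$, and $n=o(M^2)$.

Together with (3.4), this gives, for $r_0\le\rho\le r_1$,
$$M^2\ge\Phi(\rho)\ge\frac{M^2}4+\int_{r_0}^{\rho}\Big(2N+\frac{\kappa D}{M^2}\Big)\frac{dr}r . \tag{3.5}$$
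Since $\Theta(r_*,\cdot)\le M^2/8$, it follows that $r_1=e^nr_0$.

*Step 4: there is too much dissipation.* Let
$$S=\{r\in[r_0,e^{n/2}r_0]:\ N(r,t(r))\le2M^2/n\}.$$
By (3.5) and Chebyshev's inequality, $\int_Sdr/r\ge n/4$.

Take $\ell=C_1(2/n)^{1/2}$ in case P and $\ell=\ell_0$ in case H. In both cases $\gamma\ell^2\le C_2\kappa_0$, where $C_2$ is absolute and independent of $C_\sharp$. Put $\Lambda=(1+2C_2M)^{1/2}$. For large $M$ we have $\Lambda\le e^{n/2}$, and for $r\in S$,
$$t(r)-t(\Lambda r)\ge\frac{\kappa_0(\Lambda^2-1)r^2}{2M^2}\ge\frac{\gamma\ell^2r^2}M .$$
Apply Lemma 6 at $(r,t(r))$. The function $rw_r=(1+|x|^2/r^2)^{-3/2}$ increases with $r$, so $w_r\le(\rho/r)w_\rho$ for $\rho\ge r$. Therefore
$$\gamma^2M\le\int_{t(\Lambda r)}^{t(r)}\!\int|\nabla v|^2w_r\,dx\,dt\le\int_r^{\Lambda r}\frac\rho r\cdot\frac{\kappa(\rho)D(\rho,t(\rho))}{M^2}\,\frac{d\rho}\rho .$$
Integrate over $S$ with respect to $dr/r$. Using $\int_{\rho/\Lambda}^\rho\rho r^{-2}dr\le\Lambda$ and (3.5), we obtain
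$$\tfrac14\gamma^2C_\sharp M^{5/2}=\tfrac14\gamma^2Mn\le\Lambda M^2\le(1+2C_2)^{1/2}M^{5/2}.$$
This is false if $C_\sharp>4\gamma^{-2}(1+2C_2)^{1/2}$. ∎

## 4. Large velocity forces concentration of $g$

In Sections 4 and 5 we also assume that
$$f=-\nabla\psi\ \ \text{in }O\times(0,T),\qquad\psi\in L^{3/2}(0,T;L^\infty), \tag{4.1}$$
for an open set $O\subset\mathbb R^3$. We write $p=\pi+\psi$. Constants may now depend on the solution, but not on the centre or the scale.

Fix $M\ge1$ with $m\le M$ on $[0,T)$. Integrating (2.5) in time, and then using (2.3) and Hölder's inequality, we get
$$\int_{Q_r}(|\nabla v|^2+|v|^4+\pi^2)\le Cr,\qquad\int_{Q_r}(|v|^3+|p|^{3/2})\le Cr^2 \tag{4.2}$$
for every $Q_r\subset O\times(0,T)$. The pair $(v,p)$ is a suitable weak solution in each such cylinder.

**Lemma 8.** There are $\varepsilon,\theta\in(0,1)$ and $C_*$ with the following property. If $Q_\rho(y,t_0)\subset O\times(0,T)$ and
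$$\int_{t_0-\rho^2}^{t_0-\varepsilon^2\rho^2}\!\int_{B_\rho(y)}|\nabla v|^2\le\varepsilon\rho, \tag{4.3}$$
then $|v|\le C_*/\rho$ in $Q_{\theta\rho}(y,t_0)$.

*Proof.* Scale to $\rho=1$. Let $\bar v(t)$ be the mean of $v$ on $B_1$, so that $|\bar v|\le C$. Use Poincaré's inequality on the time interval in (4.3), and (2.2) on the rest. This gives $\int_{Q_1}|v-\bar v|^2\le C\varepsilon$. By the $L^4$ bound in (4.2), $\int_{Q_1}|v-\bar v|^3\le C\varepsilon^{1/2}$.

In $B_1$, the pressure $p$ is the sum of $R_iR_j[(v-\bar v)_i(v-\bar v)_j1_{B_1}]$ and a harmonic function. The Calderón–Zygmund inequality and the interior estimate for harmonic functions give, for $\theta\le1/4$,
$$(2\theta)^{-2}\int_{Q_{2\theta}}(|v|^3+|p|^{3/2})\le C\theta+C\theta^{-2}\int_{Q_1}|v-\bar v|^3 . \tag{4.4}$$
Choose $\theta$ small, then $\varepsilon$ small, and apply (F1). ∎

Call $(y,t_0)$ **$\lambda$-active** if $\sup_{Q_{\theta\lambda}(y,t_0)}|v|>C_*/\lambda$. A singular point is $\lambda$-active for all small $\lambda$.

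**Lemma 9.** There are $L,\Gamma>1$ and $\lambda_0>0$ with the following property. If $\lambda\le\lambda_0$, $Q_{\Gamma\lambda}(y,t_0)\subset O\times(0,T)$, and $(y,t_0)$ is $\lambda$-active, then
$$\int_\lambda^{\Gamma\lambda}\!\int g\big(x,t_0-r^2/L^2\big)\,r^2k_r(x-y)\,dx\,\frac{dr}r\ge1 . \tag{4.5}$$

*Proof.* Let $L\ge1/\varepsilon$, let $J\ge1$ be an integer, and put $\Gamma=L\varepsilon^{1-J}$. By Lemma 8, (4.3) fails for each $\rho_j=\varepsilon^{-j}\lambda$, $0\le j<J$.

Use (2.6) with centre $y$ and path $t(r)=t_0-r^2/L^2$, on the union of the $J$ adjacent intervals $[L\varepsilon\rho_j,L\rho_j]$. On the $j$th interval, $w_r\ge2^{-3/2}/(L\rho_j)$ on $B_{\rho_j}$. So this interval contributes at least
$$\frac{2^{-3/2}\varepsilon}L-\frac{4C_0M^4\log(1/\varepsilon)}{L^2}$$
to the second integral in (2.6). Fix $L$ so large that this number is some $c>0$. Then
$$M^2\ge cJ-C_0M\|f\|_*-6\int_\lambda^{\Gamma\lambda}K\,\frac{dr}r .$$
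Fix $J$ so large that this forces $\int K\,dr/r\ge2$. The function $h$ in (3.1) contributes at most $CL^2\int_{t_0-\Gamma^2\lambda^2}^{t_0}h\,dt$ to that integral. This is at most $1$ if $\lambda_0$ is small. ∎

**Proposition 10.**

(i) If $q<\infty$, there is no singular point in $O\times\{T\}$.

(ii) If $q=\infty$, there is a number $J_0$ with the following property. For any $\lambda\le\lambda_0$ and any $t_0$, a $\lambda$-separated set of points $y$ satisfying the hypotheses of Lemma 9 has at most $J_0$ elements.

*Proof.* (i) By Hölder's inequality, the left side of (4.5) with $t_0=T$ is at most $C\|a\|_{L^q(T-\Gamma^2\lambda^2,T)}$. This tends to zero with $\lambda$.

(ii) Let $y_1,\dots,y_j$ be such points and put $\Psi=\sum_ir^2k_r(\cdot-y_i)$. For $\lambda\le r\le\Gamma\lambda$ we have $\|\Psi\|_1\le Cj\lambda^2$, and separation gives $\|\Psi\|_\infty\le C/\lambda$. Since $g$ is bounded in $L^{3/2,\infty}$, for every $b>0$,
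$$\int g\Psi\le b\|\Psi\|_1+\|\Psi\|_\infty\int_{\{g>b\}}g\le Cj\lambda^2b+C\lambda^{-1}b^{-1/2}.$$
Take $b=j^{-2/3}\lambda^{-2}$ and sum (4.5) over the points. This gives $j\le Cj^{1/3}$. ∎

## 5. The endpoint

In this section $q=\infty$, and $(x_*,T)$ is a singular point with $x_*\in O$.

### Blow-up limits

Given $\lambda_k\to0$, put $v_k(x,t)=\lambda_kv(x_*+\lambda_kx,T+\lambda_k^2t)$, and rescale $p$ and $\pi$ correspondingly. By (2.2), (4.2), the equation and the Aubin–Lions lemma, a subsequence converges to a suitable weak solution $(V,P)$ on $\mathbb R^3\times(-\infty,0)$. The velocities converge strongly in $L^3$ on bounded sets. They also converge weakly in $L^2_{\rm loc}(\mathbb R^3)$, locally uniformly in $t\le0$, where we extend to $t=0$ by weak continuity. The limit inherits the bound (2.2) and the gradient bound in (4.2).

We need two further properties of $V$.

First, **$V\not\equiv0$ in $Q_1$**. Otherwise (4.4), applied to $v_k$ for large $k$, and (F1) would show that $(x_*,T)$ is regular.

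Second, **$V$ is regular outside a ball**. Apply Proposition 10(ii) with $\lambda=\lambda_k$ at each of the finitely many rescaled times $-j\theta^2/2\in[-2,0]$, $j=0,1,\dots$. It shows that $|v_k|\le C_*$ on $(B_{R_k}\setminus E_k)\times(-2,0)$, where $R_k\to\infty$ and $E_k$ is a union of a bounded number of unit balls. Along a subsequence, each centre of these balls converges or tends to infinity. By (F2) there is therefore an $R$ such that, on $\{|x|\ge R\}\times[-1,0]$:

- $V$ and all its spatial derivatives are bounded and continuous;
- $v_k\to V$ locally uniformly.

**Lemma 11.** The field $V(\cdot,0)$ does not vanish identically outside any ball.

*Proof.* We argue as in [ESS]. If it did, the first part of (F3) would give $\operatorname{curl}V=0$ on a half-space times $(-1,0)$. By (F1) and the bound outside $B_R$, almost every $t\in(-1,0)$ has a neighbourhood $I$ such that $V$ is bounded on $\mathbb R^3\times I$. For such $t$, (F2) and the second part of (F3) give $\operatorname{curl}V(t)=0$ on $\mathbb R^3$. So $V(t)$ is harmonic, and (2.2) forces $V(t)=0$. This contradicts $V\not\equiv0$ in $Q_1$. ∎

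### A rigidity lemma

The next lemma is needed only in case H.

**Lemma 12.** Let $U$ be a smooth, bounded, divergence-free field on $\{|x|\ge R\}$, with $\int_{R<|x|<\rho}|U|^2\le C\rho$ for all $\rho$. If
$$x\cdot U=0\qquad\text{and}\qquad\partial_i\partial_j(U_iU_j)=\tfrac12\Delta|U|^2,$$
then $U=0$.

*Proof.* Write $x=r\vartheta$ with $\vartheta\in S^2$, put $\xi=\log r$, and write $U=r^{-1}W(\xi,\vartheta)$. For each $\xi$, $W$ is a divergence-free tangent field on $S^2$. Let $b=|W|^2$, and let $\nabla_WW$ be the covariant derivative on $S^2$. Then
$$U\cdot\nabla U=r^{-3}(\nabla_WW-b\,\vartheta),\qquad\Delta|U|^2=r^{-4}(b_{\xi\xi}-3b_\xi+2b+\Delta_Sb).$$
The equation becomes
$$b_{\xi\xi}-b_\xi+\Delta_Sb=2\operatorname{div}_S\nabla_WW . \tag{5.1}$$
Integrating over $S^2$ shows that $\int_{S^2}b=c_1+c_2r$. The growth hypothesis and $b\ge0$ force $c_2=0$. Suppose that $c_1>0$.

Let $\mathsf AX=\nabla_XW$. This is a trace-free $2\times2$ matrix, so $\mathsf A^2=\frac12(\operatorname{tr}\mathsf A^2)\,\mathrm{Id}$. Integration by parts gives
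$$\int_{S^2}b\operatorname{div}_S\nabla_WW=-2\int_{S^2}W\cdot\mathsf A^2W=-\int_{S^2}b\operatorname{tr}\mathsf A^2 .$$
On the other hand, the Ricci identity on the unit sphere gives $\operatorname{div}_S\nabla_WW=\operatorname{tr}\mathsf A^2+b$. Together these yield
$$2\int_{S^2}b\operatorname{div}_S\nabla_WW=\int_{S^2}b^2 .$$
Multiplying (5.1) by $b$, we obtain $\int_{S^2}b(b_{\xi\xi}-b_\xi)\ge\int_{S^2}b^2$.

Put $z(\xi)=\|b(\xi,\cdot)\|_{L^2(S^2)}$. Since $c_1>0$, $z$ is bounded below by a positive constant. We have $zz'=\int bb_\xi$, and Cauchy–Schwarz gives $zz''\ge\int bb_{\xi\xi}$. Hence
$$z''-z'-z\ge0 .$$
Since $U$ is bounded, $z^2\le c_1\sup_{S^2}b\le Ce^{2\xi}$. The characteristic roots of this differential inequality are $\alpha_\pm=(1\pm\sqrt5)/2$, and $\alpha_+>1$. The maximum principle therefore gives $z\le Ce^{\alpha_-\xi}+\epsilon e^{\alpha_+\xi}$ for every $\epsilon>0$, with $C$ independent of $\epsilon$. Thus $z\to0$ as $\xi\to\infty$, a contradiction. So $c_1=0$ and $U=0$. ∎

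### The logarithmic lower bound

**Proposition 13.** Let $t_k\uparrow T$ be times at which (3.1) holds and $\|g(t_k)\|_{L^{3/2,\infty}}\le C$. Let $\rho_k<\rho_k'\to0$ satisfy
$$\frac{T-t_k}{\rho_k^2}\to0,\qquad n_k:=\log\frac{\rho_k'}{\rho_k}\to\infty,\qquad h(t_k)\rho_k'^2\le C .$$
Then
$$\liminf_{k\to\infty}\frac1{n_k}\int_{\rho_k<|x-x_*|<\rho'_k}g(x,t_k)^{3/2}dx>0 .$$

*Proof.* Take $x_*=0$ as the centre. Suppose that the integral is $o(n_k)$ along a subsequence. We have
$$\int_{\rho_k}^{\rho_k'}r^2k_r(x)\frac{dr}r\le C\min\Big(\frac1{\rho_k},\frac1{|x|},\frac{\rho_k'^4}{|x|^5}\Big),\qquad\int_{B_\rho}g(t_k)\le C\rho\quad\text{for all }\rho .$$
So the regions $|x|<\rho_k$ and $|x|>\rho'_k$, and the function $h$, contribute $O(1)$ to $\int_{\rho_k}^{\rho'_k}K(r,t_k)\,dr/r$. By Hölder's inequality, the annulus contributes at most $Cn_k^{1/3}\,o(n_k)^{2/3}=o(n_k)$.

Lemma 4 and $\Theta\le M^2$ now give $\int_{\rho_k}^{\rho'_k}(N+K)(r,t_k)\,dr/r=o(n_k)$. Hence there are $\lambda_k\in[\rho_k,\rho_k']$ with
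$$(N+K)(\lambda_k,t_k)\to0. \tag{5.2}$$
Take a blow-up limit $V$ along these scales, and put $U=V(\cdot,0)$. The rescaled times $s_k=(t_k-T)/\lambda_k^2$ tend to $0$. So $v_k(s_k)\to U$ weakly in $L^2_{\rm loc}$, and locally uniformly on $\{|x|\ge R\}$.

In case P, (5.2) gives $x\times U=0$. By (2.8), $\sigma^2U(\sigma\,\cdot)$ is independent of $\sigma$. It tends to zero in $L^2_{\rm loc}$ as $\sigma\to0$, so $U=0$.

In case H, (5.2) gives $x\cdot U=0$. It also gives $H_k:=\pi_k(s_k)+\frac12|v_k(s_k)|^2\to0$ in $L^1_{\rm loc}$. At time $s_k$,
$$\partial_i\partial_j(v_{k,i}v_{k,j})-\tfrac12\Delta|v_k|^2=-\Delta H_k .$$
Pass to the limit on $\{|x|>R\}$. Lemma 12 then gives $U=0$ there.

Both conclusions contradict Lemma 11. ∎

## 6. Proofs of the main results

**Proof of Theorem 2.** Take $v=u$, $f=0$, $\psi=0$, $O=\mathbb R^3$, $g=G$, $h=0$ and $q=\infty$. Part (a) is Proposition 7. Part (b) follows from Proposition 10(ii) with $\lambda\to0$. Part (c) is Proposition 13, applied to an arbitrary sequence $t_k\uparrow T$.

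For (d), suppose that $(x_*,T)$ is singular. The norm in the hypothesis is scale invariant, and since $q_1<\infty$ it tends to zero on shrinking time intervals. So any blow-up limit vanishes on $\{|x|>\alpha\sqrt{-t}\}$. This contradicts Lemma 11. ∎

**Proof of Theorem 1.** Suppose that $z_0=(x_0,t_0)$ is singular. We localize at a first singular time, following Neustupa and Penel [NP].

By (F1), some sphere $\partial B_\rho(x_0)\times\{t_0\}$ with $\rho<R$ contains no singular point. Hence $u$ is bounded on $S\times(t_0-\tau,t_0)$ for some $\tau>0$ and some open spherical shell $S\Subset B_R(x_0)$ around that sphere.

The set of times at which $\overline{B_\rho(x_0)}$ contains a singular point is relatively closed and has measure zero. Choose $t_1\in(t_0-\tau,t_0)$ outside this set, and let $t_2\in(t_1,t_0]$ be its first element after $t_1$. Translate time so that $(t_1,t_2)=(0,T)$. There is then a singular point $(x_*,T)$ with $x_*\in B_\rho(x_0)\setminus S$.

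Let $S'\Subset S$ be a smaller shell. By (F2), all spatial derivatives of $u$ are locally bounded on $(B_\rho(x_0)\cup S)\times[0,T)$, and bounded on $S'\times(0,T)$. The equation $-\Delta p=\partial_iu_j\partial_ju_i$ and (1.1) then show that $p$ and $\partial_tu$ lie in $L^{3/2}(0,T;C^k(\overline{S'}))$ for every $k$.

Let $O$ be the open ball enclosed by $S'$. Take a smooth cutoff $0\le\chi\le1$ with compact support, with $\chi=1$ on $O$ and $\nabla\chi$ supported in $S'$. Put
$$v=\chi u-\mathcal B(u\cdot\nabla\chi).$$
Here $\mathcal B$ is the Bogovskiĭ operator of $S'$. It is a right inverse of the divergence on functions of mean zero, and it is bounded from $W_0^{k,2}$ to $W_0^{k+1,2}$ for every $k$ [Ga, §III.3]. Thus $v$ is divergence free, equals $u$ in $O$, and lies in $C([0,T);H^2)\cap L^\infty(0,T;L^2)$.

The field
$$F=\partial_tv-\Delta v+v\cdot\nabla v+\nabla(\chi p)$$
is supported in $\overline{S'}$ and lies in $L^{3/2}_tL^\infty_x$. Set
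$$\psi=\Delta^{-1}\operatorname{div}F,\qquad f=F-\nabla\psi,\qquad\pi=\chi p-\psi .$$
Then $\psi\in L^{3/2}_tL^\infty_x$ and $f\in L^{3/2}_t(L^2\cap L^3)$. For almost every $t$ we have $\pi\in L^2$ and $-\Delta\pi=\partial_i\partial_j(v_iv_j)$, so $\pi=R_iR_j(v_iv_j)$. Hence (2.1) and (4.1) hold.

Since $|v|^2-\chi|u|^2$ is bounded,
$$\pi_-\le\chi p_-+h,\qquad H_+\le\chi\big(p+\tfrac12|u|^2\big)_++h,\qquad h(t)=C+\|\psi(t)\|_\infty\in L^{3/2}(0,T).$$
So (3.1) holds with $g=\chi p_-$ or $g=\chi(p+\frac12|u|^2)_+$. Hypotheses 1 and 2 give (A), because $s\le2$ is equivalent to $q\ge4$. Hypothesis 3 gives (B).

If $q<\infty$, Proposition 10(i) contradicts the singularity of $(x_*,T)$.

If $q=\infty$, then $g\in L^\infty_tL^{3/2}_x$. Since $h\in L^{3/2}$, there are times $t_k\uparrow T$ at which (3.1) holds, $\|g(t_k)\|_{3/2}\le C$, and $h(t_k)\le(T-t_k)^{-2/3}$. Apply Proposition 13 with $\rho_k=(T-t_k)^{2/5}$ and $\rho'_k=(T-t_k)^{1/3}$. It gives $\|g(t_k)\|_{3/2}\to\infty$, a contradiction. ∎

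**Proof of Corollary 3.** By weak–strong uniqueness, the solution coincides with the strong solution up to the maximal existence time $T^*$ of the latter. Suppose that $T^*\le T$. By Theorem 1, every point $(x,T^*)$ is regular. Since $|u|^3+|p|^{3/2}$ is integrable on $\mathbb R^3\times(0,T^*)$, (F1) bounds $u$ for large $|x|$ and $t$ near $T^*$. So $u$ is bounded near $T^*$, and the strong solution continues past $T^*$. This is a contradiction. ∎
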